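\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Pt}{\widetilde{\mathcal{P}}}
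\newcommand{\Wt}{\widetilde{\mathcal{W}}}

\begin{document}

\title[Convex discrepancy in three dimensions]{Exact asymptotics and a limit shape\\for the convex discrepancy\\of random points in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest deviation of an empirical measure from its mean over all convex sets, in the critical dimension three. We prove that (i) after multiplication by $n^{1/2}(\log n)^{-3/4}$ it converges almost surely, to a universal constant times the maximum of a weighted affine surface area, and (ii) the sets which realise it approach the maximisers of that functional. The proof couples a high intensity Poisson process to white noise along the unknown surface, one range of scales at a time.
\end{abstract}
\maketitle

\section{Introduction}

Let $X_1,X_2,\ldots$ be independent points of $\R^d$ with law $\mu$, and let $\mu_n=n^{-1}\sum_{i\le n}\delta_{X_i}$. The \textit{convex discrepancy} (or isotropic discrepancy) of the sample is
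\[ D_n=\sup\big\{|\mu_n(K)-\mu(K)| : K\subset\R^d \text{ compact and convex}\big\}. \]

Take $\mu$ to be uniform on a cube. If $d=2$ the convex sets satisfy a uniform central limit theorem \cite{bol78}, so $\sqrt n D_n$ converges in law. If $d\ge4$ then $D_n$ has order $n^{-2/(d+1)}$ \cite{sch75,stu77,kdr19}, which is already achieved by caps containing a bounded number of points. Dimension three is the borderline, where all scales contribute. There Stute \cite{stu77} proved that $\sqrt nD_n=O((\log n)^{3/2})$. Dudley \cite{dud82} showed that $\sqrt nD_n$ diverges at least as fast as $(\log n)^{1/2}(\log\log n)^{-1/2-\delta}$, and Talagrand \cite{tal94} obtained an upper bound of order $(\log n)^{3/4}$; see \cite{dud14} for an account of the borderline classes. These methods all lose at least a constant factor. To our knowledge it has remained open whether $D_n$ has a limit under any normalisation, how such a limit depends on $\mu$, and which sets are extremal.

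\smallskip
In this paper we answer these three questions. The guiding idea is taken from the work of Lachi\`eze-Rey and Muirhead \cite{lm21} on the critical level of shot noise fields. They couple a high intensity Poisson process to white noise, use properties that only the Gaussian model has, and return to the Poisson model by an iteration over scales.

\subsection{Asymptotics of the discrepancy}
From now on $d=3$.

\begin{assumption}\label{a:1}
The law $\mu$ has a density $\rho$ which is continuous on a convex body $\Omega\subset\R^3$ and vanishes outside $\Omega$.
\end{assumption}

Let $\cK$ be the space of non-empty compact convex subsets of $\Omega$, which is compact in the Hausdorff metric. For $K\in\cK$ with non-empty interior define the \textit{weighted affine surface area}
\[ \cA(K)=\int_{\partial K}\kappa^{1/4}\rho^{1/2}\,dS, \]
where $\kappa$ is the Gauss curvature, which exists almost everywhere by Alexandrov's theorem. Set $\cA(K)=0$ if $K$ has empty interior. Let $\cA^*=\sup_{\cK}\cA$ and $\cM=\{K\in\cK:\cA(K)=\cA^*\}$.

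\begin{theorem}[Asymptotics and limit shape]\label{t:main}
There is a universal constant $\gamma\in(0,\infty)$ such that, under Assumption \ref{a:1},
\begin{equation}\label{e:main}
\lim_{n\to\infty}\frac{\sqrt n\,D_n}{(\log n)^{3/4}}=\gamma\,\cA^*
\end{equation}
almost surely and in $L^1$. Moreover $\cM\neq\emptyset$, and almost surely every sequence $K_n\in\cK$ with $|\mu_n(K_n)-\mu(K_n)|\ge(1-o(1))D_n$ satisfies $\operatorname{dist}(K_n,\cM)\to0$.
\end{theorem}

\begin{remark}[Examples]
The affine isoperimetric inequality \cite[Section 10.5]{sch14} states that $\int_{\partial K}\kappa^{1/4}dS\le(12\pi|K|)^{1/2}$, with equality exactly for ellipsoids. So if $\mu$ is uniform on an ellipsoid, the limit in \eqref{e:main} is $\gamma\sqrt{12\pi}$ and $K_n\to\Omega$. For the uniform law on any other convex body the limit is strictly smaller. Polytopes have $\cA=0$, so for the cube the extremal sets stay away from the cube itself.
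\end{remark}

\subsection{The Gaussian limit}\label{s:gaus}
We next identify $\gamma$. Let $\Pt_\lambda=\lambda^{-1/2}(\mathcal P_\lambda-\lambda\,dx)$, where $\mathcal P_\lambda$ is a Poisson process of intensity $\lambda$ on $\R^3$, and let $\Wt$ be white noise on $\R^3$. For an integrable function $h$ on $\R^2$ put
\[ f_h(x,z)=\id_{z<h(x)}-\id_{z<0},\qquad \nu_\lambda(h)=\Pt_\lambda(f_h),\qquad W(h)=\Wt(f_h). \]
Functions defined on part of the plane are extended by zero. The difference $f_h-f_{h'}$ equals $\pm1$ on a set of volume $\|h-h'\|_1$ and vanishes elsewhere. Hence
\begin{equation}\label{e:metric}
\E\big[(W(h)-W(h'))^2\big]=\|h-h'\|_1 .
\end{equation}
Write $G(\cH)=\E\sup_{h\in\cH}W(h)$. Throughout, an expected supremum over an infinite family means the supremum of the corresponding quantities over finite subfamilies. Let $I=[0,1)^2$ and
\begin{equation}\label{e:beta}
\beta(N)=\sup\big\{G(\cH):\ \cH\subset H^2_0(I),\ |\cH|\le e^N,\ \|\Delta h\|_2\le1\text{ for all }h\in\cH\big\}.
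\end{equation}

\begin{theorem}[The constant]\label{t:const}
The limit $b=\lim_{N\to\infty}\beta(N)/(\log N)^{3/4}$ exists in $(0,\infty)$, and $\gamma=3^{-1/4}b$.
\end{theorem}

Here is the heuristic behind both results. Locally $\partial K$ is the graph of a convex function $u$, and
\[ \kappa^{1/4}dS=\Phi(D^2u)\,dx,\qquad\text{where } \Phi(A)=(\det A)^{1/4}. \]
The averages of $D^2u$ over finer and finer squares form a martingale. Since $\Phi$ is concave, the affine area $\Theta$ seen at a given scale decreases as the scale is refined. Over a block of scales whose areas differ by a factor $N$, an oscillation of the Hessian of relative size $a$ gains $\beta(N)a^{1/2}\Theta$ from the noise and reduces $\Theta$ by $\frac3{32}a^2\Theta$. There are $k\approx\log n/(2\log N)$ blocks. The best strategy lets $\Theta^4$ decrease linearly, and gains $(8/3)^{1/4}\beta(N)k^{3/4}$ times the initial affine area.

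\smallskip
The Gaussian model has an advantage in making this rigorous. By \eqref{e:metric} and the Sudakov--Fernique inequality, we may cut a function into pieces in any way and give each piece its own independent noise, without decreasing the expected supremum. However, dyadic couplings of $\Pt_\lambda$ and $\Wt$ resolve layers of thickness $\lambda^{-1/3}$, while layers down to thickness $\lambda^{-1/2}$ matter here. We therefore use the box-by-box coupling of \cite{lm21} many times, with thin boxes that follow each possible coarse approximation of the surface.

\begin{remark}[Related work]
The exponent $3/4$ first appeared for planar problems, in the work of Shor \cite{sho86} and Leighton and Shor \cite{ls89}. Our lower bound refines a surface greedily, as is done in \cite{akt84,dud82,sho86}. The closest recent results concern leading-order asymptotics for curves: the action in a Brownian potential \cite{opw25,op26}, the planar isoperimetric problem with white noise \cite{cop26}, and min-max matching \cite{copw26}. Reducing a geometric problem to one with a quadratic energy is a theme of those papers, and \eqref{e:beta} is a fourth-order, two-dimensional analogue of the problem in \cite{opw25}. Shear invariance is also a basic tool in \cite{dehp24}. For planar matching with finite power costs, where the noise acts linearly on the test function, the constants were found in \cite{aggt26}. We use none of these results, nor those of \cite{tal94}, in the proofs.
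\end{remark}

We do not have a closed form for $b$.

\begin{question}
What is the value of $b$? What is the order of the next term in \eqref{e:main}?
\end{question}

\subsection{Overview of the rest of the paper}
Section \ref{s:proof} deduces both theorems from an upper and a lower bound for graphs over a square. Section \ref{s:prelim} contains estimates on $W$ and on convex functions. Section \ref{s:sip} passes from the Poisson process to white noise. The upper bound is proved in Section \ref{s:upper} and the lower bound in Section \ref{s:lower}.

\section{The asymptotics of the discrepancy}\label{s:proof}

\subsection{Bounds for graphs}
Let $b_-$ and $b_+$ be the lower and upper limits of $\beta(N)/(\log N)^{3/4}$. They are finite by Lemma \ref{l:basic}(iii) below. Write $L_\lambda=(\log\lambda)^{3/4}$. The Hessian of a convex function $u$ is a measure with values in the positive semi-definite matrices. For a half-open square $Q$ we set $A_Q=A_Q(u)=D^2u(Q)/|Q|$.

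\begin{proposition}[Upper bound]\label{p:upper}
Let $\cU$ be a family of convex functions on $\R^2$, uniformly bounded on compact sets, and let $Q$ be a half-open square. For either choice of sign,
\[ \limsup_{\lambda\to\infty}L_\lambda^{-1}\,\E\sup_{u\in\cU}\pm\nu_\lambda(u\id_Q)\le3^{-1/4}b_-\,|Q|\sup_{u\in\cU}\Phi(A_Q(u)). \]
\end{proposition}

\begin{proposition}[Lower bound]\label{p:lower}
For $\delta>0$ let $\cV_\delta$ be the set of $v\in C_c^\infty((0,1)^2)$ with $\Id+D^2v\ge0$ and $\|v\|_\infty\le\delta$. Then
\[ \liminf_{\lambda\to\infty}L_\lambda^{-1}\,\E\sup_{v\in\cV_\delta}\nu_\lambda(v)\ge3^{-1/4}b_+, \]
and the left-hand side is strictly positive.
\end{proposition}

Let $\Pt^\rho_\lambda$ be $\lambda^{-1/2}$ times the compensated Poisson process of intensity $\lambda\rho$. We use three elementary facts.

\begin{itemize}
\item[(P1)] (Invariance) For fixed $g$, the process $(\nu_\lambda(g+h)-\nu_\lambda(g))_h$ has the law of $(\nu_\lambda(h))_h$, because $(x,z)\mapsto(x,z-g(x))$ preserves volume. If $T$ is an invertible affine map of $\R^2$, $c>0$ and $w^2=c/|\det T|$, then $(\nu_\lambda(c\,h\circ T))_h$ has the law of $(w\,\nu_{\lambda w^2}(h))_h$. Functions carried by disjoint sets contribute additively and independently. The same statements hold for $W$.
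\item[(P2)] (Monotonicity) For any family of test functions, $\E\sup_f\Pt^\rho_\lambda(f)$ is non-decreasing in $\rho$. Indeed, increasing $\rho$ adds an independent centred process, and Jensen's inequality applies.
\item[(P3)] (Concentration) If the functions $f$ are bounded by $1$ and vanish outside a common set of $\rho$-mass $V$, then $\sup_f\Pt^\rho_\lambda(f)$ has variance at most $V$, by the Poisson Poincar\'e inequality \cite[Chapter 18]{lp17}. So the expected supremum over a union of $k$ such families exceeds the largest of the $k$ expected suprema by at most $\sqrt{kV}$.
\end{itemize}

Apply Proposition \ref{p:upper} to $\cU=\{|x|^2/2+v:v\in\cV_1\}$ and $Q=I$, for which $A_I=\Id$. By (P1) and Proposition \ref{p:lower} we get $b_+\le b_-$ and $b_->0$. Thus $b$ exists and lies in $(0,\infty)$. We \textit{define} $\gamma=3^{-1/4}b$, and it remains to prove Theorem \ref{t:main} with this constant.

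\subsection{From graphs to convex bodies}
For $\cO\subset\cK$ write $S_\lambda(\cO)=\E\sup_{K\in\cO}|\Pt^\rho_\lambda(K)|$.

\begin{lemma}\label{l:local}
For each $K_0\in\cK$ and $\varepsilon>0$ there is an open neighbourhood $\cO$ of $K_0$ such that $\limsup_\lambda S_\lambda(\cO)/L_\lambda\le\gamma\cA(K_0)+\varepsilon$.
\end{lemma}

\begin{proof}
Suppose first that $K_0$ has non-empty interior. Each point of $\partial K_0$ has arbitrarily small neighbourhoods of the following kind, which we call charts. In suitable orthonormal coordinates the chart is $O\times(z^-,z^+)$ with $O$ a disc. For all $K$ close to $K_0$, the part of $K$ in the chart is $\{z\ge u_K(x)\}$, where the functions $u_K:O\to(z^-,z^+)$ are convex and uniformly Lipschitz, and $u_K\to u_{K_0}$ uniformly as $K\to K_0$. Extend $u_K$ to a convex function on $\R^2$ with the same Lipschitz constant.

Intersecting $\partial K_0$ with the closed cubes of a fine generic grid, we cover it by finitely many compact sets $\Gamma_a$ whose overlaps have zero area, each lying in a chart. Let $F_a$ be the projection of $\Gamma_a$ to the base of its chart, and let $\rho_a$ be the supremum of $\rho$ on that chart. If the charts are small enough, then
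\[ \sum_a\sqrt{\rho_a}\int_{F_a}\Phi(D^2_{\rm ac}u_{K_0})\,dx=\sum_a\sqrt{\rho_a}\int_{\Gamma_a}\kappa^{1/4}dS\le\cA(K_0)+\varepsilon, \]
where $D^2_{\rm ac}$ is the density of the absolutely continuous part of the Hessian.

In each chart choose a dyadic grid whose lines carry no mass of $D^2u_{K_0}$. Let $\mathcal Q_a$ consist of the squares of side $2^{-j}$ whose closures meet $F_a$. As $j\to\infty$,
\[ \sum_{Q\in\mathcal Q_a}|Q|\,\Phi(A_Q(u_{K_0}))\to\int_{F_a}\Phi(D^2_{\rm ac}u_{K_0})\,dx. \]
This follows from differentiation of measures, with uniform integrability supplied by $\Phi(A)^2\le\tr A$. Fix a large $j$. Hessians converge weakly under uniform convergence, so $A_Q(u_K)\to A_Q(u_{K_0})$ as $K\to K_0$. Hence for $\cO$ small enough
\begin{equation}\label{e:cover}
\sum_a\sum_{Q\in\mathcal Q_a}\sqrt{\rho_a}\,|Q|\sup_{K\in\cO}\Phi(A_Q(u_K))\le\cA(K_0)+2\varepsilon .
\end{equation}

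The cylinders $Q\times(z_a^-,z_a^+)$ cover a neighbourhood of $\partial K_0$. After shrinking $\cO$, they cover $K\triangle K_0$ for all $K\in\cO$. Partition their union into Borel sets, one inside each cylinder, and split $\id_K-\id_{K_0}$ accordingly. For each term, (P2) lets us raise the intensity to $\lambda\rho_a$ on the whole cylinder. Since fixed test functions have mean zero,
\[ \E\sup_{K\in\cO}\pm\Pt^\rho_\lambda(K)\le\sum_a\sum_{Q\in\mathcal Q_a}\sqrt{\rho_a}\;\E\sup_{K\in\cO}\mp\nu_{\lambda\rho_a}(u_K\id_Q), \]
where terms with $\rho_a=0$ are omitted. Proposition \ref{p:upper}, \eqref{e:cover} and (P3) give the claim, after renaming $\varepsilon$.

\smallskip
Now let $K_0$ have empty interior. Let $s(\lambda)$ be the value of $S_\lambda(\cK)$ for the uniform law on the unit cube. Given $\tau>0$, all $K$ near $K_0$ lie in a common box of volume $\tau/\max\rho$. By (P2) and affine invariance, $K_0$ has a neighbourhood with
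\begin{equation}\label{e:flat}
S_\lambda(\cO)\le\sqrt\tau\,s(\tau\lambda).
\end{equation}
Apply this to the unit cube with $\tau=1/4$. Together with the first case, compactness and (P3), it gives $s(\lambda)\le C\log^{3/4}(2+\lambda)+\frac12s(\lambda/4)$. Since $s(\lambda)\le2\sqrt\lambda$, iteration yields $s(\lambda)\le2C\log^{3/4}(2+\lambda)$. The claim follows from \eqref{e:flat} with $\tau$ small.
\end{proof}

\begin{lemma}\label{l:global}
We have $\liminf_\lambda S_\lambda(\cK)/L_\lambda\ge\gamma\cA^*$.
\end{lemma}

\begin{proof}
We first show that $\cA^*$ is approached by smooth bodies of positive curvature in the interior of $\Omega$. Let $K\in\cK$ have an interior point, taken as the origin, and let $g$ be its gauge function. For $0<t_1<t_2<1$ the coarea formula gives
\[ \int_{t_1}^{t_2}\cA(\{g\le t\})\,dt=\int_{\{t_1<g<t_2\}}\big(\nabla g\cdot\operatorname{adj}(D^2_{\rm ac}g)\nabla g\big)^{1/4}\rho^{1/2}\,dx. \]
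The same identity holds for $g_s=g\star\phi_s+s|x|^2\ge g$, where $\phi_s$ is an even mollifier and $s$ is small. The sets $\{g_s\le t\}$ are bodies of the required kind. As $s\to0$, $(g_s,\nabla g_s,D^2g_s)\to(g,\nabla g,D^2_{\rm ac}g)$ almost everywhere. Fatou's lemma, and the fact that $\cA(tK)\to\cA(K)$ as $t\uparrow1$, prove the assertion.

Fix such a smooth body $K_0$. Cut $\partial K_0$ into small graphs on which the Hessian and $\rho$ are nearly constant, and fill most of each with parallelograms. We obtain finitely many disjoint closed patches with the following properties. Patch $a$ is the graph of $u_a$ over the closure of $P_a=x_a+t_aA_a^{-1/2}I$, where $A_a$ is a constant positive definite matrix with $D^2u_a\ge A_a$ on $P_a$. Near this patch $\rho\ge\rho_a>0$. Finally,
\[ \sum_a\sqrt{\rho_a}\,|P_a|\Phi(A_a)\ge\cA(K_0)-\varepsilon. \]
Add to each $u_a$ the function $t_a^2v_a(A_a^{1/2}(x-x_a)/t_a)$, with $v_a\in\cV_\delta$ arbitrary. For small $\delta$ the changes occur in disjoint regions of $\Omega$ on which $\rho\ge\rho_a$. The new body is compact, connected and locally convex, hence convex. Since $t_a^2|P_a|=(|P_a|\Phi(A_a))^2$, facts (P1) and (P2) give
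\[ S_\lambda(\cK)\ge\sum_a\sqrt{\rho_a}\,|P_a|\Phi(A_a)\;\E\sup_{v\in\cV_\delta}\nu_{c_a\lambda}(v) \]
for some constants $c_a>0$. Now apply Proposition \ref{p:lower}.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:const}}
For open $\cO\subset\cK$ let $D_n(\cO)=\sup_{K\in\cO}|\mu_n(K)-\mu(K)|$, so that $D_n=D_n(\cK)$. Every $K\in\cK$ is a decreasing limit of intersections of $\Omega$ with rational polytopes, so this supremum may be taken over a countable family.

Realise the Poisson process of intensity $n\rho$ as $X_1,\ldots,X_{N}$, with $N$ an independent Poisson variable of mean $n$. Counts in any set differ from those of $X_1,\ldots,X_n$ by at most $|N-n|$, so $|\sqrt n\,\E D_n(\cO)-S_n(\cO)|\le1$. The bounded differences inequality \cite{blm13} gives
\[ \P\big[\sqrt n\,|D_n(\cO)-\E D_n(\cO)|\ge\varepsilon L_n\big]\le2e^{-2\varepsilon^2(\log n)^{3/2}}, \]
which is summable. Hence
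\begin{equation}\label{e:depois}
\big(\sqrt nD_n(\cO)-S_n(\cO)\big)/L_n\to0\quad\text{almost surely and in }L^1.
\end{equation}
Lemma \ref{l:local}, compactness, (P3) and Lemma \ref{l:global} show that $\cA^*<\infty$ and $S_n(\cK)/L_n\to\gamma\cA^*$. This proves \eqref{e:main}.

If $\mathcal F\subset\cK$ is closed and disjoint from $\cM$, the same covering argument gives an open $\cO\supset\mathcal F$ with $\limsup S_n(\cO)/L_n<\gamma\cA^*$. This is impossible for $\mathcal F=\cK$, so $\cM\ne\emptyset$. Taking $\mathcal F=\{K:\operatorname{dist}(K,\cM)\ge1/k\}$ for $k=1,2,\ldots$ and using \eqref{e:depois} proves the last assertion. \qed

\section{Properties of the Gaussian process and of convex functions}\label{s:prelim}

We use the Sudakov--Fernique inequality, Dudley's entropy bound and Gaussian concentration in their standard forms \cite{blm13,dud14}.

\subsection{Decoupling and first bounds}

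\begin{lemma}[Decoupling]\label{l:dec}
For each $u$ in an index set, suppose that $g_i(u)=\sum_kg_{ik}(u)$ in $L^1(\R^2)$, where $i$ and $k$ range over finite sets. If the $W_i$ and $W_{ik}$ are independent copies of $W$, then
\[ \E\sup_u\sum_iW_i(g_i(u))\le\E\sup_u\sum_{i,k}W_{ik}(g_{ik}(u)). \]
In particular $G(\cH+\cH')\le G(\cH)+G(\cH')$.
\end{lemma}

\begin{proof}
By \eqref{e:metric}, the increments between $u$ and $u'$ have variances $\sum_i\|g_i(u)-g_i(u')\|_1$ and $\sum_{i,k}\|g_{ik}(u)-g_{ik}(u')\|_1$ respectively. The second is at least the first, so the Sudakov--Fernique inequality applies.
\end{proof}

\begin{lemma}\label{l:basic}
The following hold with an absolute constant $C$.
\begin{enumerate}
\item[(i)] If $|\cH|\le e^N$ and $\|h\|_1\le s$ on $\cH$, then $G(\cH)\le\sqrt{2Ns}$.
\item[(ii)] Let $E\subset L^1$ be a linear space of dimension at most $D$, and let $s>0$. The ball of radius $s$ in $E$ has $G\le C\sqrt{Ds}$. Moreover there is a random variable $X$ with $\E X^{12}\le C$ such that
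\[ |W(h)|\le X\sqrt{Ds}\,(1+\|h\|_1/s)^{2/3}\quad\text{for all }h\in E. \]
\item[(iii)] If $\cH$ lies in the unit ball of $H^2(I)$, $|\cH|\le e^N$ and $N\ge4$, then $G(\cH)\le C(\log N)^{3/4}$.
\item[(iv)] Bounded subsets of $C^3(\bar I)$ have $G<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is the Gaussian maximal inequality. In (ii), the ball is covered by $(3s/t^2)^D$ balls of radius $t\le\sqrt s$ in the metric $\|\cdot\|_1^{1/2}$. By Dudley's bound and concentration, the supremum of $|W|$ over it has $L^{12}$ norm at most $C\sqrt{Ds}$. Summing over the radii $2^ks$ gives the second statement, since $1/2<2/3$. Item (iv) follows from Dudley's bound, as the entropy in the uniform norm is $O(t^{-2/3})$.

Item (iii) is of the type covered by the ellipsoid theorem of \cite{tal94}; here is a direct proof. Let $J=\lceil\log_4N\rceil$. Extend $h$ linearly and boundedly to $H^2$ of a larger torus, split its Fourier series into dyadic blocks, and restrict back to $I$. This gives $h=\sum_{j\le J}h_j+h'$, where $h_j$ lies in a fixed space of dimension $C4^j$, $\|h_j\|_1=4^{-j}a_j$ with $\sum a_j^2\le C$, and $\|h'\|_1\le C/N$. Apply Lemma \ref{l:dec}, then (i) to $h'$ and (ii) with $s=4^{-j}J^{-1/2}$ to $h_j$. By Cauchy--Schwarz,
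\[ G(\cH)\le C+CJ^{-1/4}\,\E\sup_{\sum a_j^2\le C}\sum_{j\le J}X_j(1+a_j\sqrt J)\le CJ^{3/4}. \qedhere \]
\end{proof}

\subsection{A sharp bound in one cell}
For symmetric $2\times2$ matrices $B,F$ and positive definite $A$ set
\[ q(B)=\tfrac13\big(4\tr(B^2)-(\tr B)^2\big)\ge\tfrac23\tr(B^2),\qquad q_A(F)=q(A^{-1/2}FA^{-1/2}). \]
The function $\Phi$ is concave on positive semi-definite matrices. Expanding $\log\det$ gives, locally uniformly in $A$,
\begin{equation}\label{e:taylor}
\Phi(A+F)=\Phi(A)\Big(1+\tfrac14\tr(A^{-1}F)-\tfrac3{32}q_A(F)+O(|F|^3)\Big).
\end{equation}
For $g\in H^2_0$, integration by parts gives
\begin{equation}\label{e:null}
\int q(D^2g)=\int(\Delta g)^2 .
\end{equation}
Define a seminorm on $H^2(I)$ by $\|h\|_A^2=\det A\int_Iq_A(D^2h)$. It does not change when $A$ is multiplied by a scalar. Put $\beta_m=\beta(m^24^m)$. Since $\beta$ is monotone,
\begin{equation}\label{e:betam}
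\beta_m\le Cm^{3/4}\qquad\text{and}\qquad\liminf_{m\to\infty}\frac{\beta_m}{(m\log4)^{3/4}}=b_- .
\end{equation}
The next lemma shows that neither anisotropy nor free boundary conditions increase the leading constant.

\begin{lemma}\label{l:cell}
Let $E_m\subset H^2(I)$ be linear spaces of dimension $O(4^m)$, let $M<\infty$, and let $\mathcal C$ be a compact set of positive definite matrices. Then
\[ Z_m=\sup\big\{W(h)-\beta_m\|h\|_A^{1/2}:\ h\in E_m,\ \|h\|_{H^2}\le M,\ A\in\mathcal C\big\}\ge0 \]
satisfies $\E Z_m=o(m^{3/4})$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Fix $A$ and $s>0$, and let $\cH=\cH(A,s)=\{h\in E_m:\|h\|_{H^2}\le M,\|h\|_A\le s\}$. We claim that
\begin{equation}\label{e:cell}
G(\cH)\le\beta_m\sqrt s+o(m^{3/4}).
\end{equation}
We may assume $\det A=1$. By Lemmas \ref{l:dec} and \ref{l:basic}(ii), replacing $\cH$ by a $4^{-m}$-net in $L^1$ costs $O(1)$. So we may assume $|\cH|\le e^N$ with $N=Cm4^m$.

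On $H^2_0(I)$ the seminorm $\|\cdot\|_A$ is equivalent to the $H^2$ norm. Write $h=h_0+h_1$, where $h_0$ is the $\|\cdot\|_A$-orthogonal projection of $h$ onto $H_0^2(I)$. Then $\|h_0\|_A\le s$ and $\|h_1\|_{H^2}\le C$. The two resulting families satisfy $G(\cH)\le G(\cH_0)+G(\cH_1)$.

The area-preserving substitution $y=A^{1/2}x$ turns $s^{-1/2}\cH_0$ into a family of functions $g\in H^2_0(P)$, where $P=A^{1/2}I$. By \eqref{e:null} they satisfy $\|\Delta g\|_2\le1$. Given $\varepsilon>0$, place in $I$ disjoint translates $y_a+tP$, $a\le k$, with $kt^2\ge1-\varepsilon$. Here $k$ depends only on $A$ and $\varepsilon$. The functions $\sum_at^2g_a((\cdot-y_a)/t)$, with the $g_a$ chosen freely from the family, are admissible in \eqref{e:beta} for $\beta(kN)$. By (P1), for large $m$,
\[ (1-\varepsilon)s^{-1/2}G(\cH_0)\le\beta(kN)\le\beta_m . \]

After the same substitution each $h_1$ is biharmonic. So $\cH_1$ is bounded in $C^3$ on compact subsets of $(0,1)^2$, uniformly in $m$. Cut $I$ into squares of side $\delta$. By Lemma \ref{l:basic}(iv), the squares not touching $\partial I$ contribute at most $C_\delta$ to $G(\cH_1)$. On each of the at most $4/\delta$ other squares, $h_1$ is the sum of a bounded affine function and a remainder which has $H^2$ norm at most $C\delta$ when viewed as a function on $I$. By (P1) and Lemmas \ref{l:dec} and \ref{l:basic}, such a square contributes at most $C_\delta+C\delta^{3/2}m^{3/4}$. Hence $G(\cH_1)\le C_\delta+C\delta^{1/2}m^{3/4}$. As $\varepsilon$ and $\delta$ are arbitrary, \eqref{e:cell} follows.

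Finally, given $\varepsilon>0$ there is a finite set of pairs $(A',s)$, independent of $m$, with the following property. For each $(h,A)$ in the definition of $Z_m$, some pair has $h\in\cH(A',s)$ and $s\le\|h\|_A+\varepsilon$. The supremum of $W$ over each $\cH(A',s)$ has variance at most $M$. So \eqref{e:cell} gives $\E Z_m\le\beta_m\sqrt\varepsilon+o(m^{3/4})$.
\end{proof}

\subsection{Multiscale approximation of convex functions}\label{s:approx}
Let $\cU$ be as in Proposition \ref{p:upper} and let $u\in\cU$. Constants may depend on the local bounds on $\cU$. In particular $\tr D^2u$ has mass at most some $C_0$ on $[-1,2)^2$.

Let $\cD_j$ be the set of half-open dyadic squares of side $2^{-j}$. For $Q\in\cD_j$ with lower left corner $x_Q$, write $\theta^Q(x)=\theta(2^j(x-x_Q))$, and let $3Q$ be the union of $Q$ and its eight neighbours. Fix $\phi\in C_c^\infty((0,1)^2)$ with integral one, and $\chi\in C_c^\infty((-1,2)^2)$ whose integer translates sum to one. Let $p_Q$ be the polynomial of degree at most two with $\int\phi^Q\partial^\alpha(u-p_Q)=0$ for all $|\alpha|\le2$. Define
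\[ u_j=\sum_{Q\in\cD_j}\chi^Qp_Q,\qquad e(Q)=\max_{Q'}\Big(4^j\|p_{Q'}-p_Q\|_{L^\infty(Q)}+|A_{Q'}-D^2p_Q|\Big), \]
where $Q'$ ranges over the squares of $\cD_j\cup\cD_{j+1}$ inside $3Q$. Let $A_j$ and $e_j$ be the functions equal to $A_Q$ and $e(Q)$ on each $Q\in\cD_j$. Then $(A_j)$ is a martingale on $I$, and $u_j|_I$ lies in a fixed space of dimension at most $C4^j$. Expanding $u_j-p_Q$ and $u_{j+1}-p_Q$ in the partitions of unity gives the pointwise bound
\begin{equation}\label{e:point}
4^j|u_{j+1}-u_j|+2^j|\nabla(u_{j+1}-u_j)|+|D^2u_j-A_j|+|A_{j+1}-A_j|\le Ce_j .
\end{equation}

\begin{lemma}\label{l:approx}
\textup{(i)} For all $j\ge0$, $4^j\|u-u_j\|_{L^1(I)}+2^j\|\nabla(u-u_j)\|_{L^1(I)}\le C$.

\textup{(ii)} For each $t\ge1$ there is a set $B_t=B_t(u)\subset I$ with $|B_t|\le C/t$ such that $\tr A_Q\le t$ for all dyadic $Q\subset I$ not contained in $B_t$, and
\begin{equation}\label{e:carl}
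\sum_{Q\subset I,\ Q\not\subset B_t}|Q|\,e(Q)^2\le Ct .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $e(Q)$ is at most a constant times a fixed finite sum of terms
\begin{equation}\label{e:theta}
|Q|^{-1}\Big|\int\theta^Q\,dF\Big| .
\end{equation}
Here $F$ is an entry of $D^2u$, and $\theta$ vanishes outside $[-1,2)^2$, has integral zero, and is Lipschitz on each square of $\cD_1$. By scaling take $Q=I$. For $A_{Q'}-D^2p_I$ use $\theta=\id_{Q'}/|Q'|-\phi$. Each coefficient of $p_{Q'}-p_I$ equals $\int\zeta u$ for some $\zeta\in C_c^\infty((-1,2)^2)$ which annihilates quadratic polynomials. Such a $\zeta$ is a sum of third derivatives of functions in $C_c^\infty((-1,2)^2)$, and two integrations by parts give the required form.

It follows that $\int_Ie_j\le C$. Since $u_j\to u$ uniformly on $I$, summing \eqref{e:point} proves (i).

For (ii) we use a Calder\'on--Zygmund decomposition. If $t<C_0$ take $B_t=I$. Otherwise let $T$ range over the maximal dyadic squares in $[-1,2)^2$, of side at most one, with $\tr A_T>t$. They satisfy $\tr A_T\le4t$ and $\sum|T|\le C_0/t$. Put $B_t=I\cap\bigcup3T$. Only \eqref{e:carl} needs proof. Restrict $F$ to $[-1,2)^2$ and write $F=g\,dx+\sum_TF_T$, where $F_T$ is $F|_T$ minus its average on $T$. Then $F_T$ has total variation at most $Ct|T|$. Also $\|g\|_\infty\le Ct$ and $\|g\|_1\le C$, so $\|g\|_2^2\le Ct$.

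Let $Q\not\subset B_t$. Any $T$ meeting $3Q$ is strictly smaller than $Q$, so $\theta^Q$ is Lipschitz on $T$. The contribution of $\sum F_T$ to \eqref{e:theta} is therefore at most
\[ e'(Q)=Ct\sum_{T\subset3Q}(|T|/|Q|)^{3/2}. \]
We have $e'(Q)\le Ct$ and $\sum_Q|Q|e'(Q)\le Ct\sum_T|T|\le C$. Hence $\sum_Q|Q|e'(Q)^2\le Ct$.

For the remaining part let $\Pi_jg=\sum_{Q\in\cD_j}\id_Q|Q|^{-1}\int\theta^Qg$. Expand $g=\sum_{l\in\Z}g_l$ in dyadic martingale differences, where $g_l$ has mean zero on squares of $\cD_l$ and is constant on squares of $\cD_{l+1}$. If $l>j$, the Lipschitz property gives $\|\Pi_jg_l\|_2\le C2^{j-l}\|g_l\|_2$. If $l\le j$, then $\Pi_jg_l$ vanishes on $Q$ unless $3Q$ meets two squares of $\cD_{l+1}$, which gives $\|\Pi_jg_l\|_2\le C2^{(l-j)/2}\|g_l\|_2$. By Young's inequality $\sum_j\|\Pi_jg\|_2^2\le C\|g\|_2^2\le Ct$, and \eqref{e:carl} follows.
\end{proof}

\section{A strong invariance principle along convex surfaces}\label{s:sip}

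\subsection{The coupling on a fixed grid}
We start from the following consequence of the Koml\'os--Major--Tusn\'ady construction \cite{kmt75}.

\begin{lemma}[{\cite[Lemma 4.5]{lm21}}]\label{l:ucl}
There are absolute constants $C,c>0$ with the following property. For each $s\ge1$, a Poisson variable $N$ of mean $s$ and a standard Gaussian $Z$ can be coupled so that $\P[|N-s-\sqrt sZ|\ge t]\le Ce^{-ct}$ for all $t\ge1$.
\end{lemma}

Say that a random variable $Y$ has \textit{type} $V$ if $\E e^{\theta Y}\le e^{C\theta^2V}$ for all $|\theta|\le c\sqrt\lambda$. For at most $e^N$ such variables, with $N\ge1$ and any joint law, the exponential moment method gives
\begin{equation}\label{e:max}
\E\max|Y|\le C\big(\sqrt{VN}+N/\sqrt\lambda\big).
\end{equation}
By the Poisson exponential formula, $\nu_\lambda(h)-\nu_\lambda(h')$ has type $\|h-h'\|_1$.

\begin{lemma}\label{l:coup}
Let $g$ be integrable, and let $\ell,s>0$ satisfy $\lambda\ell^2s\ge1$. On an extension of the probability space there is a copy $W^g$ of $W$ such that
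\[ \nu_\lambda(g+h)-\nu_\lambda(g)-W^g(h)\quad\text{has type}\quad\frac{\|h\|_1}{\lambda\ell^2s} \]
for every integrable $h:\R^2\to s\Z$ that is constant on the squares of the grid $\ell\Z^2$.
\end{lemma}

\begin{proof}
By (P1) we may take $g=0$. Tile $\R^3$ by boxes of size $\ell\times\ell\times s$. Independently in each box, couple the Poisson count and the white noise mass by Lemma \ref{l:ucl}. The function $f_h$ is constant on each box. So the error is $\lambda^{-1/2}$ times a signed sum of $\|h\|_1/(\ell^2s)$ independent centred variables with uniformly exponential tails.
\end{proof}

\subsection{Following the surface}
Fix integers $m\ge1$ and $0\le r<m$. Let $J$ be the largest integer with $J\equiv r\pmod m$ and $16^J\le\lambda/\log\lambda$, and let $\cJ=\{r,r+m,\ldots,J-m\}$. In the rest of this section and in the next, $u$ and $u_j$ are restricted to $I$ when they appear as arguments of $\nu_\lambda$ or $W$.

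\begin{proposition}\label{p:sip}
Let $\cU$ be as in Proposition \ref{p:upper} and let the $W_j$ be independent copies of $W$. For large $\lambda$,
\[ \E\sup_{u\in\cU}\pm\nu_\lambda(u)\le\E\sup_{u\in\cU}\sum_{j\in\cJ}W_j(u_{j+m}-u_j)+C_m\sqrt J\log J . \]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $m$. Set $j_0=r$ and $j_{i+1}=j_i+m\lceil(J-j_i)/(2m)\rceil$, until $j_k=J$. Then $k\le C\log J$ and
\begin{equation}\label{e:half}
2j_{i+1}\le J+j_i+m .
\end{equation}

\smallskip
\textit{Discretisation.} The functions $u_{j_i}$ form a bounded subset of a subspace of $W^{1,1}(I)$ of dimension $C4^{j_i}$. Let $U_i=U_i(u)$ be a point within distance $4^{-J}$ of $u_{j_i}$, taken from a minimal net of this set. The \textit{history} $\omega_i(u)=(U_0,\ldots,U_i)$ takes at most $e^{N_i}$ values, where $N_i=CJ4^{j_i}$. Since $N_i/\sqrt\lambda\le C\sqrt J$, \eqref{e:max} shows that
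\begin{equation}\label{e:rule}
\E\max|Y|\le C\sqrt J\quad\text{for any }e^{CN_i}\text{ variables of type }C4^{-j_i}.
\end{equation}

By Lemma \ref{l:approx}(i), $h_i=U_{i+1}-U_i$ satisfies $\|h_i\|_1\le C4^{-j_i}$ and $\|\nabla h_i\|_{L^1(I)}\le C2^{-j_i}$. Average $h_i$ over squares of side $\ell_i=2^{j_i-2j_{i+1}}$, and round the result to a multiple of $s_i=4^{-j_{i+1}}$. Call this function $\bar h_i$; it is determined by $\omega_{i+1}$. The Poincar\'e inequality gives $\|h_i-\bar h_i\|_1\le C4^{-j_{i+1}}$. By \eqref{e:half}, for large $\lambda$,
\begin{equation}\label{e:intensity}
\lambda\ell_i^2s_i\ge(\log\lambda)\,4^{2J+j_i-3j_{i+1}}\ge4^{j_{i+1}-j_i}.
\end{equation}

\smallskip
\textit{The two ends.} By \eqref{e:rule}, $\E\sup_u|\nu_\lambda(U_0)|\le C\sqrt J$. Bronshtein's theorem \cite{bro76} states that a uniformly bounded, uniformly Lipschitz family of convex functions on a square has $t$-nets of cardinality $e^{C/t}$ in the uniform norm. So there are brackets $u^-\le u\le u^+$ on $I$ with $u^+-u^-\le\lambda^{-1/2}$, taking at most $e^{C\sqrt\lambda}\le e^{CN_k}$ values. Since $f_h$ is increasing in $h$, we have $\pm\nu_\lambda(u)\le\pm\nu_\lambda(u^\pm)+1$. Also $\|u^\pm-U_k\|_1\le C4^{-J}$. By \eqref{e:rule},
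\[ \E\sup_u\pm\big(\nu_\lambda(u)-\nu_\lambda(U_k)\big)\le C\sqrt J . \]

\smallskip
\textit{Coupling.} For each $i<k$ and each value $\omega$ of $\omega_i$, apply Lemma \ref{l:coup} with $(g,\ell,s)=(U_i,\ell_i,s_i)$, and call the resulting process $W^\omega$. These processes can be defined together, by taking them conditionally independent given the Poisson process. Write
\begin{align*}
\nu_\lambda(U_{i+1})-\nu_\lambda(U_i)-W^{\omega_i}(\bar h_i)={}&\big[\nu_\lambda(U_i+h_i)-\nu_\lambda(U_i+\bar h_i)\big]\\
&+\big[\nu_\lambda(U_i+\bar h_i)-\nu_\lambda(U_i)-W^{\omega_i}(\bar h_i)\big].
\end{align*}
Both brackets are indexed by $\omega_{i+1}$. Both have type $C4^{-j_{i+1}}$, the second by \eqref{e:intensity}. Hence \eqref{e:rule} gives
\begin{equation}\label{e:coupled}
\E\sup_u\pm\nu_\lambda(u)\le\E\sup_u\sum_{i<k}\pm W^{\omega_i}(\bar h_i)+Ck\sqrt J .
\end{equation}
What follows uses only the law of each $W^\omega$, which is symmetric, so we take the plus sign.

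\smallskip
\textit{Removing the dependence on the history.} Let $W'_0,\ldots,W'_{k-1}$ be independent copies of $W$. Define the numbers
\[ V_i(\omega)=\E\sup_{u:\,\omega_i(u)=\omega}\ \sum_{i\le l<k}W'_l(\bar h_l),\qquad V_k=0, \]
and the random variables
\[ Y_\omega=\max_{u:\,\omega_i(u)=\omega}\big[W^\omega(\bar h_i)+V_{i+1}(\omega_{i+1})\big]-V_i(\omega). \]
Jensen's inequality in $W'_{i+1},\ldots,W'_{k-1}$ shows that $\E Y_\omega\le0$. By Gaussian concentration, $Y_\omega-\E Y_\omega$ has type $C4^{-j_i}$. So $\E\max_\omega Y_\omega\le C\sqrt J$ for each $i$. Telescoping gives $\sum_iW^{\omega_i}(\bar h_i)\le V_0(\omega_0)+\sum_iY_{\omega_i}$. The right-hand side of \eqref{e:coupled} is therefore at most
\[ \E\sup_u\sum_{i<k}W'_i(\bar h_i)+Ck\sqrt J . \]

Finally apply Lemma \ref{l:dec} to the decomposition
\[ \bar h_i=\sum_{j\in\cJ\cap[j_i,j_{i+1})}(u_{j+m}-u_j)+(\bar h_i-h_i)+(h_i-u_{j_{i+1}}+u_{j_i}). \]
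For each $i$, the second term contributes at most $C\sqrt J$ by Lemma \ref{l:basic}(i). The third has norm at most $2\cdot4^{-J}$ and lies in a space of dimension $C4^J$, so it contributes at most $C$ by Lemma \ref{l:basic}(ii).
\end{proof}

\section{The upper bound}\label{s:upper}

In this section we prove Proposition \ref{p:upper}. By (P1) we may take $Q=I$. Adding $\eta|x|^2/2$ to every $u$ does not change the expected supremum, and changes $\sup_u\Phi(A_I(u))$ by $o(1)$ as $\eta\to0$. So we may assume that $D^2u\ge\eta\,\Id$ on $\cU$, for a fixed $\eta>0$. Put $\Theta^*=\sup_u\Phi(A_I(u))$.

We fix a large $\Lambda$, then a large $m$, and then let $\lambda\to\infty$. Constants $C$ do not depend on $\Lambda$, $m$ or $\lambda$, constants $C_\Lambda$ do not depend on $m$ or $\lambda$, and all estimates are uniform in $u$.

\subsection{Good and bad blocks}
For each $u$ there is a residue $r$ modulo $m$ such that the levels $j\equiv r$ contribute at most $C\Lambda/m$ to the sum \eqref{e:carl} with $t=\Lambda$. By (P3) we may assume that $r$ is the same for all $u\in\cU$. Let $J$ and $\cJ$ be as in Proposition \ref{p:sip}, and put $\sigma=J^{-1/2}$.

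A \textit{block} is a square $Q\subset I$ in $\cD_j$ with $j\in\cJ$. Write $\langle\cdot\rangle_Q$ for the average over $Q$. The block is \textit{good} for $u$ if no dyadic subsquare of $Q$ of level at most $j+m$ is contained in $B_\Lambda$, and
\begin{equation}\label{e:good}
\Big\langle e_j^2+e_{j+m}^2+\frac1m\sum_{l=j}^{j+m-1}e_l^2\Big\rangle_Q\le\Lambda^2\sigma^2 .
\end{equation}
Otherwise it is \textit{bad}. We claim that
\begin{equation}\label{e:fewbad}
\sum_{Q\text{ bad}}|Q|\le\frac{CJ}{m\Lambda}+4^m .
\end{equation}
Blocks contained in $B_\Lambda$ have total area at most $(J/m)|B_\Lambda|$. Any other block failing the first condition contains a maximal dyadic subsquare of $B_\Lambda$ of level in $(j,j+m]$. That subsquare determines the block, so these blocks have total area at most $4^m$. Over the remaining blocks, the integrals of the function in \eqref{e:good} sum to at most $C\Lambda/m$, by \eqref{e:carl} and the choice of $r$. Markov's inequality completes the proof of \eqref{e:fewbad}.

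For a block $Q$ of level $j$ let $h_Q=(u_{j+m}-u_j)\id_Q$ if $Q$ is good, and $h_Q=0$ otherwise. A square $Q\subset I$ of level $l\in[r,J)$ lies in a unique block of level in $(l-m,l]$. Let $d_Q=(u_{l+1}-u_l)\id_Q$ if that block is bad, and $d_Q=0$ otherwise. Proposition \ref{p:sip} and Lemma \ref{l:dec} give
\begin{equation}\label{e:split}
\E\sup_u\pm\nu_\lambda(u)\le\E\sup_u\sum_QW_Q(h_Q)+\E\sup_u\sum_QW'_Q(d_Q)+o(J^{3/4}),
\end{equation}
where the $W_Q$ and $W'_Q$ are independent copies of $W$.

\subsection{The bad blocks}
Let $\pi$ be the measure on $I\times\{r,\ldots,J-1\}$ given by $J^{-1}$ times Lebesgue measure on each level. We regard quantities indexed by squares as functions on this space. By \eqref{e:fewbad}, the part $\mathcal B$ belonging to bad blocks has $\pi(\mathcal B)\le C/\Lambda$ for large $\lambda$. Lemma \ref{l:approx}(ii) gives, for every $t\ge1$,
\[ \pi(e>t\sigma)\le|B_t|+\frac{Ct}{Jt^2\sigma^2}\le\frac Ct,\qquad\text{and so}\qquad\int(1+e/\sigma)^{4/5}d\pi\le C. \]

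For $Q\in\cD_l$, the function $y\mapsto4^l\sigma^{-1}d_Q(x_Q+2^{-l}y)$ lies in a fixed finite-dimensional space. By \eqref{e:point} it is bounded by $Ce(Q)/\sigma$. By (P1) and Lemma \ref{l:basic}(ii),
\[ W'_Q(d_Q)\le C|Q|\sigma^{1/2}X_Q\,(1+e(Q)/\sigma)^{2/3}, \]
where $X_Q$ does not depend on $u$ and $\E X_Q^{12}\le C$. H\"older's inequality with exponents $12$, $6/5$ and $12$ now gives
\begin{equation}\label{e:bad}
\E\sup_u\sum_QW'_Q(d_Q)\le CJ^{3/4}\,\E\sup_u\int_{\mathcal B}X(1+e/\sigma)^{2/3}d\pi\le C\Lambda^{-1/12}J^{3/4}.
\end{equation}

\subsection{The good blocks}
Let $Q$ be a good block of level $j$. Then $A_Q$ lies in the compact set $\{A\ge\eta\,\Id,\ \tr A\le\Lambda\}$. From \eqref{e:point}, \eqref{e:good} and the orthogonality of martingale increments,
\begin{equation}\label{e:incr}
\big\langle|A_{j+m}-A_Q|^2\big\rangle_Q\le C\Lambda^2m\sigma^2,\qquad\big\langle|D^2h_Q-(A_{j+m}-A_Q)|^2\big\rangle_Q\le C\Lambda^2\sigma^2,
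\end{equation}
and $\langle h_Q^2\rangle_Q\le C16^{-j}\Lambda^2m\sigma^2$. So the function $y\mapsto4^j(\sigma\sqrt m)^{-1}h_Q(x_Q+2^{-j}y)$ has norm at most $C\Lambda$ in $H^2(I)$. It lies in a space $E_m$ of dimension $C4^m$ which does not depend on $Q$ or $u$. By (P1) and Lemma \ref{l:cell},
\[ W_Q(h_Q)\le|Q|\,\sigma^{1/2}m^{1/4}Z_Q+\beta_m|Q|\,\Phi(A_Q)\big\langle q_{A_Q}(D^2h_Q)\big\rangle_Q^{1/4}, \]
where $Z_Q\ge0$ is a copy of $Z_m$ that does not depend on $u$. Put $w_Q=\langle q_{A_Q}(A_{j+m}-A_Q)\rangle_Q$. By \eqref{e:incr}, the last factor above is at most $w_Q^{1/4}+C_\Lambda\sigma^{1/2}$. The blocks have total area at most $J/m$. Hence
\begin{equation}\label{e:goodsum}
\E\sup_u\sum_QW_Q(h_Q)\le\beta_m\sup_u\sum_{Q\text{ good}}|Q|\,\Phi(A_Q)w_Q^{1/4}+\varepsilon_mJ^{3/4},
\end{equation}
where $\varepsilon_m=m^{-3/4}\E Z_m+C_\Lambda\beta_m/m$ tends to zero as $m\to\infty$ with $\Lambda$ fixed.

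The remaining sum is deterministic, and we bound it by the loss of affine area. Let $\Theta_j=\int_I\Phi(A_j)$. By concavity, $\Theta_j$ is non-increasing, $\Theta_j\le\Theta^*$, and $\Phi(A_Q)-\langle\Phi(A_{j+m})\rangle_Q\ge0$ for every block $Q$ of level $j$. On a good block, \eqref{e:incr} gives $|A_{j+m}-A_Q|\le C2^m\Lambda\sqrt m\,\sigma$, which tends to zero as $\lambda\to\infty$. The linear term in \eqref{e:taylor} averages to zero, so
\[ \Phi(A_Q)w_Q\le\big(\tfrac{32}3+o(1)\big)\big(\Phi(A_Q)-\langle\Phi(A_{j+m})\rangle_Q\big). \]
By H\"older's inequality on each level,
\[ \sum_{Q\text{ good}}|Q|\,\Phi(A_Q)w_Q^{1/4}\le\big(\tfrac{32}3+o(1)\big)^{1/4}\sum_{j\in\cJ}\big(\Theta_j^3(\Theta_j-\Theta_{j+m})\big)^{1/4}. \]
Fix $\tau>0$. At most $\Theta^*/\tau$ levels have $\Theta_j-\Theta_{j+m}>\tau$, and each contributes at most $\Theta^*$ to the last sum. Over the other levels,
\[ \sum\Theta_j^3(\Theta_j-\Theta_{j+m})\le\int_0^{\Theta^*}(s+\tau)^3ds\le\tfrac14(\Theta^*+\tau)^4 . \]
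Using H\"older's inequality over the levels, and that $\tau$ is arbitrary, we obtain
\begin{equation}\label{e:budget}
\sum_{Q\text{ good}}|Q|\,\Phi(A_Q)w_Q^{1/4}\le\big((8/3)^{1/4}\Theta^*+o(1)\big)(J/m)^{3/4}.
\end{equation}

\subsection{Proof of Proposition \ref{p:upper}}
We have $J\sim\log\lambda/(2\log4)$ and $(8/3)^{1/4}2^{-3/4}=3^{-1/4}$. So \eqref{e:split}, \eqref{e:bad}, \eqref{e:goodsum} and \eqref{e:budget} give
\[ \limsup_{\lambda\to\infty}L_\lambda^{-1}\,\E\sup_u\pm\nu_\lambda(u)\le3^{-1/4}\frac{\beta_m}{(m\log4)^{3/4}}\,\Theta^*+\varepsilon_m+C\Lambda^{-1/12}. \]
Let $m\to\infty$ along a sequence realising the lower limit in \eqref{e:betam}, and then let $\Lambda\to\infty$. \qed

\section{The lower bound}\label{s:lower}

\subsection{Finite-size criterion}
We show that a single finite family which does well against white noise can be reused at all scales against the Poisson process.

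\begin{proposition}[Finite-size criterion]\label{p:fsc}
For each $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon\ge2$ with the following property. Let $N\ge1$, and let $\cH\subset C_c^\infty((0,1)^2)$ be a non-empty family with $|\cH|\le e^N$ whose members satisfy $\|\Delta h\|_2\le1$ and $\|D^3h\|_2\le\sqrt N$. Then for every integer $R\ge C_\varepsilon\sqrt N$ and every $\delta>0$,
\[ \liminf_{\lambda\to\infty}L_\lambda^{-1}\,\E\sup_{v\in\cV_\delta}\nu_\lambda(v)\ge\frac{(1-\varepsilon)^2G(\cH)-C_\varepsilon\sqrt N/R}{3^{1/4}(2\log R)^{3/4}} . \]
\end{proposition}

\begin{proof}
Let $\Lambda\ge2$ be a large constant depending only on $\varepsilon$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\lambda\to\infty$ and may depend on $\varepsilon$, $\cH$ and $R$, whereas $C_\varepsilon$ depends on $\varepsilon$ alone. Put
\[ k=\Big\lfloor\frac{\log\lambda}{4\log R}\Big\rfloor,\qquad k'=\lfloor(1-\varepsilon)k\rfloor,\qquad\ell_i=\frac{R^{-i}}k,\qquad a_i=\Big(\frac8{3(k-i)}\Big)^{1/2}. \]
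Note that $a_i\le C_\varepsilon k^{-1/2}$ for $i<k'$.

\smallskip
\textit{The construction.} Start from $v_0=0$. Given $v_i$ with $i<k'$, let $A_i=\Id+D^2v_i$, and cut $I$ into squares $S$ of side $R^{-i}$. Let $A_S$ be the value of $A_i$ at the centre of $S$. Call $S$ \textit{active} if the eigenvalues of $A_S$ lie in $[1/\Lambda,\Lambda]$. For active $S$ let $T_S=A_S^{1/2}/\Phi(A_S)$, which has determinant one. Tile the plane by the lattice translates $P=x_P+\ell_iT_S^{-1}I$ and keep those inside $S$. They have area $\ell_i^2$ and cover all but a fraction $O(1/k)$ of $S$. For each kept $P$ choose $h_P\in\cH$, and set
\[ g_P(x)=a_i\Phi(A_S)^2\ell_i^2\,h_P\big(T_S(x-x_P)/\ell_i\big),\qquad v_{i+1}=v_i+\sum_Pg_P . \]
Then $D^2g_P=a_iA_S^{1/2}(D^2h_P)A_S^{1/2}$. The next two steps hold for all choices of the $h_P$.

\smallskip
\textit{Convexity.} The second derivatives of $v_{i+1}-v_i$ are $O(k^{-1/2})$, and its third derivatives are $O(k^{-1/2}/\ell_i)$. So the oscillation of $A_i$ on a square $S$ of step $i$ is
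\[ O\Big(k^{-1/2}\sum_{l<i}\min\{1,kR^{l-i}\}\Big)=O(k^{-1/2}\log k). \]
Only active squares are modified. By induction, for large $\lambda$, all eigenvalues of all the $A_i$ lie in $[1/(2\Lambda),2\Lambda]$. Also $\|v_{k'}\|_\infty=o(1)$. Hence $v_{k'}\in\cV_\delta$.

\smallskip
\textit{Loss of affine area.} Let $\Theta_i=\int_I\Phi(A_i)$, and let $\Theta_i'=\sum_P|P|\Phi(A_S)$, the sum being over the parallelograms of step $i$. On an inactive square, $A_i$ has an eigenvalue above $\Lambda/2$ or below $2/\Lambda$. In both cases $\Phi(A_i)\le(2/\Lambda)^{1/4}(1+\tr A_i)$. Since $\int_I\tr A_i=2$,
\begin{equation}\label{e:active}
\Theta_i-3(2/\Lambda)^{1/4}-o(1)\le\Theta'_i\le\Theta_i+o(1).
\end{equation}
By \eqref{e:taylor}, \eqref{e:null} and $\|\Delta h_P\|_2\le1$,
\[ \Theta_{i+1}-\Theta_i\ge\sum_P\int_PD\Phi(A_i):D^2g_P-\tfrac3{32}a_i^2\Theta'_i-o(1/k). \]
The assumption on $D^3h$ gives
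\[ \|\nabla A_i\|_2\le C_\varepsilon k^{-1/2}\sqrt N\sum_{l<i}\ell_l^{-1}\le C_\varepsilon k^{-1/2}\frac{\sqrt N}{R\ell_i}. \]
As $\int_PD^2g_P=0$, we may subtract from $D\Phi(A_i)$ its average over $P$. The Poincar\'e and Cauchy--Schwarz inequalities then bound the first-order term in absolute value by $C_\varepsilon\ell_i\|\nabla A_i\|_2\,a_i\le C_\varepsilon\sqrt N/(Rk)$. Therefore
\[ \Theta_{i+1}\ge\Big(1-\frac1{4(k-i)}\Big)\Theta_i-\frac{C_\varepsilon\sqrt N/R+o(1)}k . \]
We have $\Theta_0=1$ and $1-x/4\ge(1-x)^{1/4}$ on $[0,1]$. So $\Theta_i\ge(1-i/k)^{1/4}-C_\varepsilon\sqrt N/R-o(1)$. Choose $\Lambda$, and then the lower bound on $R/\sqrt N$, large in terms of $\varepsilon$. By \eqref{e:active}, $\Theta'_i\ge(1-\varepsilon)(1-i/k)^{1/4}$ for all $i<k'$ and large $\lambda$. With $w_P=a_i^{1/2}|P|\Phi(A_S)$, this reads
\begin{equation}\label{e:weights}
\sum_Pw_P\ge(1-\varepsilon)(8/3)^{1/4}k^{-1/4}.
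\end{equation}

\smallskip
\textit{The gain.} We now choose each $h_P$ to maximise $\nu_\lambda(v_i+g_P)-\nu_\lambda(v_i)$. For a deterministic possible value $v$ of $v_i$, let
\[ Y(v)=\sum_P\max_{h_P\in\cH}\big[\nu_\lambda(v+g_P)-\nu_\lambda(v)\big], \]
so that $\nu_\lambda(v_{i+1})-\nu_\lambda(v_i)=Y(v_i)$. By (P1) the summands are independent. The one indexed by $P$ has the law of $w_PM(\lambda w_P^2)$, where $M(s)=\max_{h\in\cH}\nu_s(h)$. Every cell has high intensity, since $\lambda w_P^2\ge C_\varepsilon^{-1}\lambda^\varepsilon k^{-9/2}$.

As $s\to\infty$, $M(s)$ converges in law to $\max_{\cH}W$, and each of its exponential moments stays bounded. By Gaussian concentration the limit is sub-Gaussian about its mean, with parameter $\max_{\cH}\|h\|_1$, which is at most an absolute constant. Hence $\E M(s)\to G(\cH)$. Moreover, for large $s$ the variable $\xi=\E M(s)-M(s)$ satisfies
\[ \E e^{t\xi}\le1+t^2\,\E[\xi^2e^{|\xi|}]\le e^{Ct^2},\qquad0\le t\le1, \]
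with $C$ absolute.

There are at most $\ell_i^{-2}$ parallelograms at step $i$, and each has $w_P\le w:=C_\varepsilon\ell_i^2k^{-1/4}$. The number of possible values of $v_i$ is at most $\exp(N\sum_{l<i}\ell_l^{-2})\le\exp(2NR^{-2}\ell_i^{-2})$. Using the exponential moment of order $t/w$, with $t=\sqrt N/R$, we get
\[ \E\max_v\big[\E Y(v)-Y(v)\big]\le\frac wt\,\ell_i^{-2}\big(2NR^{-2}+Ct^2\big)\le C_\varepsilon k^{-1/4}\sqrt N/R . \]
Together with \eqref{e:weights} and $G(\cH)\ge0$, this gives
\[ \E Y(v_i)\ge(8/3)^{1/4}k^{-1/4}\big((1-\varepsilon)G(\cH)-C_\varepsilon\sqrt N/R-o(1)\big). \]
Summing over $i<k'$ and substituting the value of $k$ proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{p:lower}}
For positivity take $\cH=\{0,h\}$, where $h\in C_c^\infty((0,1)^2)$ and $\|\Delta h\|_2=1$. Then $G(\cH)>0$, and the bound in Proposition \ref{p:fsc} is positive once $R$ is large.

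For the sharp bound let $N$ be large, and let $\cH$ be admissible in \eqref{e:beta} with $G(\cH)\ge\beta(N)-1$. Convolve each $h\in\cH$ with an even mollifier of radius $N^{-1/2}$. The result $h'$ satisfies
\[ \|\Delta h'\|_2\le1,\qquad\|D^3h'\|_2\le C\sqrt N,\qquad\|h-h'\|_1\le C/N. \]
By Lemmas \ref{l:dec} and \ref{l:basic}(i), this lowers $G$ by at most a constant. Let $t=(1+4N^{-1/2})^{-1}$. After a common translation, the functions $t^2h'(\cdot/t)$ belong to $C_c^\infty((0,1)^2)$. They satisfy the hypotheses of Proposition \ref{p:fsc} with $CN$ in place of $N$, and their family has $G\ge t^2(\beta(N)-C)$.

Apply Proposition \ref{p:fsc} with $R=\lceil\sqrt N\log N\rceil$, so that $2\log R\sim\log N$. Letting $N\to\infty$ along a sequence realising $b_+$ gives the lower bound $(1-\varepsilon)^23^{-1/4}b_+$. Finally let $\varepsilon\to0$. \qed

\begin{thebibliography}{COPW26}

\bibitem[AKT84]{akt84} M. Ajtai, J. Koml\'os and G. Tusn\'ady. On optimal matchings. \textit{Combinatorica} 4 (1984), 259--264.

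\bibitem[AGGT26]{aggt26} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717.

\bibitem[Bol78]{bol78} E. Bolthausen. Weak convergence of an empirical process indexed by the closed convex subsets of $I^2$. \textit{Z. Wahrsch. Verw. Gebiete} 43 (1978), 173--181.

\bibitem[BLM13]{blm13} S. Boucheron, G. Lugosi and P. Massart. \textit{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem[Bro76]{bro76} E. M. Bronshtein. $\varepsilon$-entropy of convex sets and functions. \textit{Siberian Math. J.} 17 (1976), 393--398.

\bibitem[COP26]{cop26} X. Cheng, F. Otto and M. Palmieri. Asymptotics of a planar isoperimetric problem with a white-noise volume term. arXiv:2609.08726.

\bibitem[COPW26]{copw26} X. Cheng, F. Otto, M. Palmieri and A. Wachtel. A geometrically linear approximation of min-max optimal matching. arXiv:2609.08680.

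\bibitem[DEHP24]{dehp24} B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. Preprint, 2024.

\bibitem[Dud82]{dud82} R. M. Dudley. Empirical and Poisson processes on classes of sets or functions too large for central limit theorems. \textit{Z. Wahrsch. Verw. Gebiete} 61 (1982), 355--368.

\bibitem[Dud14]{dud14} R. M. Dudley. \textit{Uniform Central Limit Theorems}, second edition. Cambridge University Press, 2014.

\bibitem[KMT75]{kmt75} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \textit{Z. Wahrsch. Verw. Gebiete}  32 (1975), 111--131.

\bibitem[KDR19]{kdr19} G. Kur, Y. Dagan and A. Rakhlin. Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. Preprint, 2019.

\bibitem[LM21]{lm21} R. Lachi\`eze-Rey and S. Muirhead. Asymptotics for the critical level and a strong invariance principle for high intensity shot noise fields. arXiv:2111.09180.

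\bibitem[LP17]{lp17} G. Last and M. Penrose. \textit{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem[LS89]{ls89} T. Leighton and P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \textit{Combinatorica} 9 (1989), 161--187.

\bibitem[OP26]{op26} F. Otto and M. Palmieri. Quantitative homogenization of the maximal action of curves in a Brownian potential. arXiv:2604.27519.

\bibitem[OPW25]{opw25} F. Otto, M. Palmieri and C. Wagner. On minimizing curves in a Brownian potential. Preprint, 2025.

\bibitem[Sch75]{sch75} W. M. Schmidt. Irregularities of distribution IX. \textit{Acta Arith.} 27 (1975), 385--396.

\bibitem[Sch14]{sch14} R. Schneider. \textit{Convex Bodies: The Brunn--Minkowski Theory}, second edition. Cambridge University Press, 2014.

\bibitem[Sho86]{sho86} P. W. Shor. The average-case analysis of some on-line algorithms for bin packing. \textit{Combinatorica} 6 (1986), 179--200.

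\bibitem[Stu77]{stu77} W. Stute. Convergence rates for the isotrope discrepancy. \textit{Ann. Probab.} 5 (1977), 707--723.

\bibitem[Tal94]{tal94} M. Talagrand. Matching theorems and empirical discrepancy computations using majorizing measures. \textit{J. Amer. Math. Soc.} 7 (1994), 455--537.

\end{thebibliography}

\medskip
\noindent\textit{Correction.} In the proof of Lemma \ref{l:cell}, the rescaled family should read $s^{-1}\cH_0$ rather than $s^{-1/2}\cH_0$. Its members satisfy $\|\Delta g\|_2\le1$ after the substitution, and $G(s^{-1}\cH_0)=s^{-1/2}G(\cH_0)$ by (P1), so the display that follows holds as written.

\end{document}
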